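\documentclass[10pt,a4paper]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\red}{red}

\begin{document}

\begin{abstract}
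We prove that every connected component of the Berkovich generic fiber of the Rapoport--Zink space of a $p$-divisible group is contractible, whatever its Newton polygon. We prove the same for unramified Rapoport--Zink spaces of symplectic type when $p$ is odd. This extends the known description of their connected components to all homotopy groups. As an application, the quotients of these spaces by torsion-free discrete groups of quasi-isogenies are aspherical. The proof shows that tubes around schemes of finite subgroups are weakly contractible. It uses neither resolution of singularities nor a description of the irreducible components of the special fiber.
\end{abstract}

\title{Contractibility of linear and symplectic Rapoport--Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $k$ be an algebraic closure of $\mathbb{F}_p$, and let $W=W(k)$. To a $p$-divisible group $\XX$ over $k$, possibly with endomorphisms and a polarization, Rapoport and Zink \cite{RZ} attach a formal scheme $\cM$ over $W$. It classifies $p$-divisible groups equipped with a quasi-isogeny from $\XX$ modulo $p$. For a complete non-archimedean extension $K$ of $W[1/p]$, the generic fiber $\cM_K$ is an analytic space in the sense of Berkovich. Its underlying topological space is locally compact and, by \cite{Ber99}, locally contractible. This paper addresses the problem of determining its homotopy type.

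The answer is classical for the first examples. The Lubin--Tate space is a disjoint union of open polydiscs. Each component of Drinfeld's space retracts onto a Bruhat--Tits building, see \cite{Ber95}. In both cases the components are contractible.

In general, the reduced special fiber $\cM_{\red}$ is a locally finite union of projective varieties, which may be singular and may meet in a complicated way. Its set of connected components was determined by Viehmann in the linear and Siegel cases \cite{Vie1,Vie2}, by Chen, Kisin and Viehmann for unramified data \cite{CKV}, and by Gleason, Lim and Xu in general \cite{GLX}. The usual tool for going beyond $\pi_0$ is Berkovich's theorem that the generic fiber of a polystable formal scheme retracts onto a skeleton \cite{Ber99}. It requires polystable models of large open subsets of $\cM_K$, and such models are not known in general.

We solve the problem, for all Newton polygons, in the following two cases.
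\begin{enumerate}
\item[(L)] $\XX$ is a $p$-divisible group with no additional structure.
\item[(C)] The prime $p$ is odd, and $\XX$ has an action of the ring of integers $\cO$ of a finite unramified extension of $\qq_p$, together with an $\cO$-linear principal polarization.
\end{enumerate}
The spaces in (C) are the local counterparts of Siegel and Hilbert--Siegel modular varieties at primes of good reduction.

\begin{thm}\label{thm-main}
In cases \textup{(L)} and \textup{(C)}, every connected component of $\cM_K$ is weakly contractible. If $K$ has a countable dense subset, for example if $K=W[1/p]$ or $K=\mathbb{C}_p$, then every connected component is contractible.
\end{thm}

Let $J$ be the $p$-adic group of self-quasi-isogenies of $\XX$; in case (C) they are required to be $\cO$-linear and to respect the polarization up to $\qq_p^\times$. Quotients of $\cM$ by torsion-free discrete subgroups of $J$ occur in the uniformization of Shimura varieties along isogeny classes \cite[Chapter 6]{RZ}. For these we obtain the following.

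\begin{cor}\label{cor-main}
Let $\Gamma\subset J$ be a torsion-free discrete subgroup. Then every connected component of $\Gamma\backslash\cM_K$ is aspherical. Its fundamental group is the stabilizer in $\Gamma$ of a component of $\cM_K$ above it.
\end{cor}

Here is an outline of the proof. A projective variety $Y$ over $k$ can be embedded in a formally smooth formal scheme over $W$, and it then has a tube in the generic fiber. By Berthelot's fibration lemma \cite[\S1.3]{Bth}, the topological cohomology and the principal coverings of this tube do not depend on the embedding. We call a morphism of projective varieties a \emph{tube equivalence} if it preserves these invariants. We show that this property can be checked on finite closed covers, and that it holds for a family of nonempty linear subspaces of a projective space. The dimension of the subspaces may jump, and their equations may be Frobenius-linear.

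Each component of $\cM_{\red}$ is an increasing union of projective schemes which parametrize finite subgroups of a bi-infinitesimal $p$-divisible group $X$. Write $\Sub_m(X)$ for the reduced scheme of subgroups of order $p^m$; in case (C) the subgroups are required to be $\cO$-stable and Lagrangian (Definition \ref{def-sub}). The main step is the following statement, which has to be proved in families for the induction to work.

\begin{thm}\label{thm-sub}
Let $S$ be a reduced projective $k$-scheme, and let $X$ be a $p$-divisible group over $S$ whose geometric fibers are nonzero and bi-infinitesimal. In case \textup{(C)}, suppose that $X$ has an $\cO$-action and an $\cO$-linear polarization of degree $p^{2m}$. Then $\Sub_m(X)\to S$ is a tube equivalence.
\end{thm}

The induction divides out copies of $\alpha_p$. Factoring isogenies in this way is a device from the study of supersingular abelian varieties \cite{OO,LO}. The shape of the argument is that of Fogarty's proof that punctual Hilbert schemes are connected \cite{Fog}. The contraction used on the fibers is Berkovich's \cite[\S6.1]{Ber90}.

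The same question can be asked for any local Shimura datum and any parahoric level, and we do not settle it in that generality. Remark \ref{rmk-limits} explains why our induction does not cover linear and unitary data with arbitrary signature.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item A \emph{projective variety} is a reduced projective $k$-scheme. It may be reducible, disconnected or empty. Closed subsets and fiber products of projective varieties carry the reduced structure.
\item For a vector bundle $\mathcal{E}$, we write $\PP(\mathcal{E})$ for the scheme of lines in $\mathcal{E}$.
\item For a vector $v=(v_i)$ over a valued field, $|v|=\max_i|v_i|$ and $v^{(p)}=(v_i^p)$.
\item For a family of subsets $(S_\tau)$ and a nonempty set $I$ of indices, $S_I=\bigcap_{\tau\in I}S_\tau$.
\item A $p$-divisible group over a field is \emph{bi-infinitesimal} if it and its dual are connected. A \emph{polarization} is an isogeny $\lambda:X\to X^\vee$ with $\lambda^\vee=-\lambda$.
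\item Cohomology of an analytic space means sheaf cohomology of its underlying topological space.
\end{itemize}

\section{Preliminaries}

\subsection{Quasi-equivalences}
Zariski open subsets of a special fiber give closed subsets of the generic fiber. We therefore need a substitute for weak homotopy equivalence which behaves well under closed covers. In this subsection all spaces are locally compact, Hausdorff and $\sigma$-compact.

\begin{Def}
A continuous map $f:U\to T$ is a \emph{quasi-equivalence} if
\begin{itemize}
\item $f^*:H^i(T,A)\to H^i(U,A)$ is bijective for every abelian group $A$ and every $i$, and
\item for every discrete group $G$, pullback is an equivalence from $G$-torsors on $T$ to $G$-torsors on $U$.
\end{itemize}
\end{Def}

If two of the maps $f$, $g$ and $g\circ f$ are quasi-equivalences, then so is the third.

\begin{lemma}\label{lem-top}
A continuous map $f:U\to T$ is a quasi-equivalence in each of the following situations.
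\begin{enumerate}[\textup{(}i\textup{)}]
\item The spaces are compact, and every fiber of $f$ is nonempty and contractible.
\item There are finite covers $(U_\tau)$ of $U$ and $(T_\tau)$ of $T$, both open or both closed, such that $f(U_\tau)\subset T_\tau$ and every map $U_I\to T_I$ is a quasi-equivalence.
\item There are increasing sequences of compact subsets $U_j\subset U$ and $T_j\subset T$, whose interiors cover $U$ and $T$, such that $f$ restricts to quasi-equivalences $U_j\to T_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For cohomology, the three assertions follow from the Vietoris--Begle theorem, the Mayer--Vietoris spectral sequence and the Milnor exact sequence, respectively; see \cite{Bre}.

We turn to torsors. In (i), the stalk of a direct image sheaf at $t$ is the set of sections over $f^{-1}(t)$. Hence $f_*G=G$. A $G$-torsor $P$ on $U$ is trivial on each fiber, so $f_*P$ is a $G$-torsor, and $f_*$ is quasi-inverse to $f^*$.

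In (ii), sheaves glue along finite open or closed covers, and the property of being a $G$-torsor can be checked on stalks. So torsors on $T$ and on $U$ are described by equivalent gluing data. In (iii), torsors on $T$ are the same as compatible systems of torsors on the $T_j$, and likewise for $U$.
\end{proof}

\begin{lemma}\label{lem-hurewicz}
If $U$ is locally contractible and the map from $U$ to a point is a quasi-equivalence, then $U$ is weakly contractible.
\end{lemma}

\begin{proof}
The space $U$ is nonempty and connected. Its universal covering is a torsor under $\pi_1(U)$, so it is trivial, and $U$ is simply connected. Sheaf cohomology and singular cohomology agree on $U$ \cite[III.1]{Bre}. Thus $H^i(U,A)=0$ for all $A$ and all $i>0$, which gives $H_i(U,\zz)=0$ for $i>0$. Now apply the Hurewicz theorem.
\end{proof}

\subsection{Some contractible analytic domains}
Let $L$ be a complete non-archimedean extension of $\qq_p$. The closed polydisc with center $v$ and polyradius $\rho=(\rho_i)$ has a unique maximal point, its Gauss point. It is the multiplicative seminorm
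\begin{equation}\label{eq-gauss}
f\longmapsto \max_\alpha|\partial_\alpha f(v)|\,\rho^\alpha ,
\end{equation}
where the $\partial_\alpha$ are the divided partial derivatives. Replace $v$ by a variable point of the polydisc and $\rho$ by $t\rho$, for $t\in[0,1]$. The formula then defines a contraction of the polydisc onto its Gauss point. We need a projective variant, for domains which become linear only after a field extension.

\begin{lemma}\label{lem-domain}
Let $A$ be a matrix over $L$ with $n+1$ columns and with entries of absolute value at most $1$. Let $|p|\le r<1$. If the set
\[
B=\{x\in\PP^{n,\mathrm{an}}_L : |Ax^{(p)}|\le r|x|^p\}
\]
is nonempty, then it is contractible.
\end{lemma}

\begin{proof}
Let $L'$ be a completed algebraic closure of $L$. Then $B$ is the quotient of the compact space $B_{L'}$ by the absolute Galois group of $L$ \cite[Corollary 1.3.6]{Ber90}. It is enough to contract $B_{L'}$ equivariantly.

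Choose a matrix $A'$ over $L'$ whose entries are $p$-th roots of those of $A$. For a vector $v$ over a complete extension of $L'$, set
\[
\|v\|=\max\bigl(|v|,\ r^{-1/p}|A'v|\bigr).
\]
We have $|Av^{(p)}-(A'v)^{(p)}|\le|p||v|^p\le r|v|^p$, and therefore
\[
\|v\|^p=\max\bigl(|v|^p,\ r^{-1}|Av^{(p)}|\bigr).
\]
So the norm $\|\cdot\|$ is independent of the choice of $A'$. In particular it is Galois invariant. The set $B_{L'}$ is defined by $\|x\|=|x|$.

Put $A'$ in Smith normal form over the valuation ring of $L'$. This gives coordinates in which
\[
|v|=\max_i|v_i|,\qquad \|v\|=\max_i w_i|v_i|,
\]
for some real numbers $w_i\ge1$.

Let $x\in B_{L'}$ and $t\in[0,1]$. Represent $x$ by a vector $v$ over its completed residue field, with $|v|=\|v\|=1$. At the Gauss point of the polydisc $\{u:\|u-v\|\le t\}$, the $i$-th coordinate has absolute value $\max(|v_i|,t/w_i)$. Both norms take the value $1$ at this point, so it has an image $h(x,t)\in B_{L'}$. For a homogeneous polynomial $f$ of degree $e$, formula \eqref{eq-gauss} gives
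\[
\frac{|f(h(x,t))|}{|h(x,t)|^{e}}
=\max_\alpha\ \frac{|\partial_\alpha f(x)|}{|x|^{e-|\alpha|}}\;t^{|\alpha|}\,w^{-\alpha}.
\]
Thus $h$ is independent of $v$ and continuous in $(x,t)$.

We have $h(x,0)=x$. For $t=1$ the polydisc is the unit ball of $\|\cdot\|$, so $h(x,1)$ does not depend on $x$. Finally, the definition of $h$ involves only the two norms, and not the coordinates. Hence $h$ is Galois equivariant.
\end{proof}

\section{Tubes}

\subsection{Thickenings}
Fix a complete non-archimedean extension $K$ of $W[1/p]$.

\begin{Def}
A \emph{thickening} of a projective variety $Y$ is a Noetherian formal scheme $\fY$, formally smooth and formally of finite type over $\Spf W$, with an identification $\fY_{\red}=Y$.
\end{Def}

For example, the completion of $\PP^n_W$ along a closed embedding of $Y$ is a thickening. We write $\fY_K$ for the base change to $K$ of the generic fiber of $\fY$, and $\red:\fY_K\to Y$ for the reduction map. We use the following facts from \cite[\S1]{Ber96}.
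\begin{itemize}
\item The formation of $\fY_K$ commutes with products.
\item If $V\subset Y$ is open, then $\red^{-1}(V)$ is closed and is the generic fiber of $\fY|_V$. If $V$ is affine, it is an increasing union of affinoid domains whose interiors, relative to $\red^{-1}(V)$, cover it.
\item If $Z\subset Y$ is closed, then the \emph{tube} $\red^{-1}(Z)$ is open. It is the generic fiber of the completion of $\fY$ along $Z$, which is a thickening of $Z$.
\end{itemize}

Given thickenings $\fY_1$ and $\fY_2$ of $Y$, let $\fY_{12}$ be the completion of $\fY_1\times_W\fY_2$ along the diagonal copy of $Y$. It is again a thickening of $Y$. The next lemma is a topological form of Berthelot's fibration lemma.

\begin{lemma}\label{lem-fibration}
The two projections $(\fY_{12})_K\to(\fY_i)_K$ are quasi-equivalences.
\end{lemma}

\begin{proof}
By symmetry we may take $i=1$. Cover $Y$ by finitely many affine opens over which the module of continuous differentials of $\fY_2/W$ is free. Their intersections have the same properties. By Lemma \ref{lem-top}(ii), it suffices to work over one such open, on which $\fY_i=\Spf A_i$.

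Formal smoothness gives a morphism $u:\Spf A_1\to\Spf A_2$ inducing the identity on reduced schemes. The completion of $A_2\widehat\otimes_WA_2$ along the diagonal is a power series ring $A_2[[t_1,\dots,t_d]]$. Pulling back along $u$, we find that $\fY_{12}=\Spf A_1[[t_1,\dots,t_d]]$ over our open set.

The map in question is therefore the projection $T\times D\to T$, where $T=(\Spf A_1)_K$ and $D$ is an open unit polydisc. Exhaust $T$ by affinoids $T_j$, and $D$ by closed polydiscs $D_j$. The maps $T_j\times D_j\to T_j$ have contractible fibers. We conclude by Lemma \ref{lem-top}(i) and (iii).
\end{proof}

\subsection{Tube equivalences}
A \emph{lift} of a morphism $f:Y'\to Y$ of projective varieties is a morphism of thickenings $\fY'\to\fY$ which induces $f$. Lifts exist with any prescribed target $\fY$. Indeed, take any thickening $\fY''$ of $Y'$, and complete $\fY''\times_W\fY$ along the graph of $f$.

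\begin{Def}
A morphism $f$ of projective varieties is a \emph{tube equivalence} if it has a lift whose generic fiber $\fY'_K\to\fY_K$ is a quasi-equivalence.
\end{Def}

\begin{lemma}\label{lem-formal}
Let $f:Y'\to Y$ and $g:Y''\to Y'$ be morphisms of projective varieties.
\begin{enumerate}[\textup{(}i\textup{)}]
\item If $f$ is a tube equivalence, then the generic fiber of every lift of $f$ is a quasi-equivalence.
\item If two of $f$, $g$ and $f\circ g$ are tube equivalences, then so is the third.
\item Let $(Y'_\tau)$ and $(Y_\tau)$ be finite closed covers with $f(Y'_\tau)\subset Y_\tau$. If every map $Y'_I\to Y_I$ is a tube equivalence, then so is $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two lifts $\fY'_i\to\fY_i$, for $i=1,2$, induce a lift $\fY'_{12}\to\fY_{12}$ which commutes with both projections. So (i) follows from Lemma \ref{lem-fibration}. For (ii), choose composable lifts and use (i). For (iii), choose a lift of $f$. The tubes of the $Y'_\tau$ and of the $Y_\tau$ are finite open covers of the two generic fibers. Their intersections are the tubes of the $Y'_I$ and of the $Y_I$. Apply (i) and Lemma \ref{lem-top}(ii).
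\end{proof}

\subsection{Families of linear spaces}
An additive map $\pi$ between modules in characteristic $p$ is \emph{$p$-linear} if $\pi(ax)=a^p\pi(x)$.

\begin{prop}\label{prop-linear}
Let $S$ be a projective variety, and let $\mathcal{E}$, $\mathcal{F}$ and $\mathcal{G}$ be vector bundles on $S$. Let $u:\mathcal{E}\to\mathcal{F}$ be linear, and let $\pi:\mathcal{E}\to\mathcal{G}$ be $p$-linear. Let $Y\subset\PP(\mathcal{E})$ be the closed subset of lines killed by both $u$ and $\pi$, and let $S_0\subset S$ be its image. Then $Y\to S_0$ is a tube equivalence.
\end{prop}

\begin{proof}
We may assume $S=S_0$. A twist of $\mathcal{E}$ by a line bundle is a subbundle of a trivial bundle, so we obtain a closed embedding $\PP(\mathcal{E})\subset S\times\PP^n$. Locally on $S$, the subset $Y\subset S\times\PP^n$ is cut out by linear and $p$-linear equations. Raising the linear equations to the $p$-th power does not change their zero set. So $S$ has a finite cover by affine opens, over each of which $Y$ is the zero set of $\bar Ax^{(p)}$ for a matrix $\bar A$ of regular functions.

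Let $\fS$ be a thickening of $S$, and let $\fY$ be the completion of $\fS\times\PP^n$ along $Y$. By Lemma \ref{lem-top}(ii), it suffices to treat $\fY_K\to\fS_K$ over $T=\red^{-1}(V)$, where $V$ is an affine open on which such a matrix $\bar A$ exists. Lift $\bar A$ to a matrix $A$ of functions on $\fS|_V$. The inverse image of $T$ is
\[
U=\{(s,x)\in T\times\PP^{n,\mathrm{an}} : |A(s)x^{(p)}|<|x|^p\}.
\]

Let $\delta(s)$ be the largest absolute value of a minor of size $n+1$ of $A(s)$, with $\delta=0$ if there are no such minors. The function $\delta$ is continuous. Since $Y\to S$ is surjective, $\bar A$ has rank at most $n$ at every point, so $\delta<1$ on $T$. By Smith normal form, for each $s$ there is a nonzero vector $y$ with
\[
|A(s)y|\le\delta(s)^{1/(n+1)}|y|.
\]
After a finite field extension we can write $y=x^{(p)}$.

Exhaust $T$ by affinoids $T_j$. By compactness we can choose numbers $r_j<1$, strictly increasing to $1$, such that $r_j\ge|p|$ and $r_j\ge\delta^{1/(n+1)}$ on $T_j$. Put
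\[
U_j=\{(s,x)\in T_j\times\PP^{n,\mathrm{an}} : |A(s)x^{(p)}|\le r_j|x|^p\}.
\]
These sets are compact, and their interiors cover $U$. The fibers of $U_j\to T_j$ are nonempty by the choice of $r_j$. They are therefore contractible by Lemma \ref{lem-domain}. The result follows from Lemma \ref{lem-top}(i) and (iii).
\end{proof}

\section{Schemes of finite subgroups}

To treat both cases together, put $\cO=\zz_p$ in case (L). Let $\mathcal{T}$ be the finite set of $\zz_p$-algebra homomorphisms $\cO\to k$. In case (L) it has one element.

\subsection{Subgroups of height one}\label{sub-heightone}
Let $X$ be a $p$-divisible group with $\cO$-action over a projective variety $S$. Its Lie algebra is a direct sum of vector bundles
\[
\Lie X=\bigoplus_{\tau\in\mathcal{T}}\Lie_\tau X,
\]
where $\cO$ acts on $\Lie_\tau X$ through $\tau$. The $p$-operation $\pi:\Lie X\to\Lie X$ is $p$-linear, because $X$ is commutative, and it commutes with $\cO$.

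We use the correspondence between group schemes of height one and $p$-Lie algebras \cite[Exp.\ VII$_{\mathrm A}$, \S7]{SGA3} in the following form. A subbundle $\mathcal{L}\subset\Lie X$ killed by $\pi$ is the Lie algebra of a unique finite locally free subgroup $\alpha(\mathcal{L})\subset X$ of height one. Its geometric fibers are isomorphic to $\alpha_p^{\operatorname{rk}\mathcal{L}}$. A homomorphism $f:X\to X'$ kills $\alpha(\mathcal{L})$ if and only if $\Lie f$ kills $\mathcal{L}$.

The locus where a quasi-isogeny is an isogeny is a closed subscheme \cite[Proposition 2.9]{RZ}. Over a reduced base, this condition can therefore be checked on geometric fibers. Let $\lambda$ be a polarization of $X$, and let $q:X\to X/H$ be the quotient by a finite locally free subgroup. We say that $\lambda$ \emph{descends} to $X/H$ if the quasi-isogeny $(q^\vee)^{-1}\lambda q^{-1}$ is an isogeny. This implies $H\subset\ker\lambda$.

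\begin{lemma}\label{lem-alpha}
Let $X$ be a bi-infinitesimal $p$-divisible group with $\cO$-action over an algebraically closed extension $k'$ of $k$.
\begin{enumerate}[\textup{(}i\textup{)}]
\item Every nonzero $\cO$-stable finite subgroup $H\subset X$ contains $\alpha(\ell)$ for some $\tau$ and some line $\ell\subset\Lie_\tau X$ killed by $\pi$.
\item Let $\lambda$ be an $\cO$-linear polarization of $X$, and let $I\subset\mathcal{T}$. For $\tau\in I$, let $\ell_\tau\subset\Lie_\tau X$ be a line killed by $\pi$ and by $\Lie\lambda$. Then $\lambda$ descends to $X/\alpha(\bigoplus_{\tau\in I}\ell_\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H$ and its Cartier dual are connected, so $H$ contains a copy of $\alpha_p$. The kernel of $\pi$ on $\Lie H$ is thus a nonzero $k'$-subspace. It is stable under $\cO$, so it contains a line in some $\Lie_\tau X$. This proves (i).

For (ii), let $M$ be the covariant Dieudonn\'e module of $X$. The polarization gives a nondegenerate alternating form on $M[1/p]$. It is integral on $M$ and satisfies $\langle ax,y\rangle=\langle x,ay\rangle$ for $a\in\cO$. Hence distinct eigenspaces of $\cO$ are orthogonal. Quotients of $X$ by finite subgroups correspond to Dieudonn\'e lattices $M'\supset M$. The subgroup lies in $\ker\lambda$ if and only if $M'$ lies in the dual lattice $M^\vee$, and $\lambda$ descends if and only if the form is integral on $M'$.

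The groups $\alpha(\ell_\tau)$ have order $p$ and lie in $\ker\lambda$, and $\cO$ acts on them through distinct characters. So the lattice belonging to their sum is
\[
M'=M+\sum_{\tau\in I}W(k')\,v_\tau ,
\]
where the $v_\tau\in M^\vee$ lie in distinct eigenspaces. All the pairings $\langle v_\tau,v_{\tau'}\rangle$ vanish, including those with $\tau=\tau'$. The form is therefore integral on $M'$.
\end{proof}

\subsection{The induction}

\begin{Def}\label{def-sub}
Let $X$ be a $p$-divisible group over a projective variety $S$, and let $m\ge0$.
\begin{itemize}
\item In case (L), $\Sub_m(X)$ is the reduced $S$-scheme of finite locally free subgroups $H\subset X$ of order $p^m$.
\item In case (C), $X$ has an $\cO$-action and an $\cO$-linear polarization $\lambda$ of degree $p^{2m}$. Then $\Sub_m(X)$ is the reduced $S$-scheme of $\cO$-stable finite locally free subgroups $H$ of order $p^m$ such that $\lambda$ descends to $X/H$. The descended polarization is necessarily principal.
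\end{itemize}
\end{Def}

In both cases $\Sub_m(X)$ is closed in the Hilbert scheme of the finite $S$-scheme $X[p^m]$. It is therefore a projective variety.

\begin{proof}[Proof of Theorem \ref{thm-sub}]
We argue by induction on $m$, for all $S$ and $X$ at once. Write $Z=\Sub_m(X)$, and let $H\subset X_Z$ be the universal subgroup. If $m=0$ then $Z=S$, so assume $m>0$.

We begin by constructing closed covers of $S$ and $Z$. For $\tau\in\mathcal{T}$, let $P(\tau)\subset\PP(\Lie_\tau X)$ be the set of lines killed by $\pi$ and, in case (C), by $\Lie\lambda$. Let $S_\tau\subset S$ be its image. Let $Q(\tau)\subset\PP(\Lie_\tau X_Z)$ be the set of lines killed by $\pi$ and by the linear map
\[
\Lie X_Z\to\Lie(X_Z/H).
\]
These are the lines $\ell$ with $\pi(\ell)=0$ and $\alpha(\ell)\subset H$. Let $Z_\tau\subset Z$ be the image of $Q(\tau)$.

The sets $S_\tau$ and $Z_\tau$ are closed. The $Z_\tau$ cover $Z$ by Lemma \ref{lem-alpha}(i) applied to $H$. The $S_\tau$ cover $S$ by the same lemma, applied to $X[p]$ in case (L) and to $\ker\lambda$ in case (C). Moreover $Z_\tau$ maps into $S_\tau$, since $H\subset\ker\lambda$ in case (C). By Lemma \ref{lem-formal}(iii), it suffices to prove that $Z_I\to S_I$ is a tube equivalence for every nonempty $I\subset\mathcal{T}$. We may assume that $S_I$ is nonempty.

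Let $P$ be the fiber product over $S$ of the $P(\tau)$ with $\tau\in I$. Let $Q$ be the fiber product over $Z$ of the corresponding $Q(\tau)$. We have a commutative square
\[
\begin{array}{ccc}
Q&\longrightarrow&P\\
\big\downarrow&&\big\downarrow\\
Z_I&\longrightarrow&S_I .
\end{array}
\]
Factor each vertical map by choosing the lines $\ell_\tau$ one at a time. By the definition of $S_I$ and $Z_I$, each step is surjective, and it is of the type considered in Proposition \ref{prop-linear}. So both vertical maps are tube equivalences.

It remains to treat the top map. Over $P$ we have tautological lines $\ell_\tau$ for $\tau\in I$. They are killed by $\pi$, because $P$ is reduced. Put
\[
N=\alpha\Bigl(\bigoplus_{\tau\in I}\ell_\tau\Bigr),\qquad X'=X_P/N.
\]
The subgroup $N$ is $\cO$-stable of order $p^{|I|}$, and the geometric fibers of $X'$ are nonzero and bi-infinitesimal. In case (C), Lemma \ref{lem-alpha}(ii) shows that $\lambda$ descends to a polarization of $X'$. Its degree is $p^{2(m-|I|)}$, and in particular $|I|\le m$. In case (L) we have $|I|=1\le m$.

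Taking inverse images under $X_P\to X'$ gives a morphism
\[
\Sub_{m-|I|}(X')\longrightarrow P\times_SZ.
\]
It is a proper monomorphism, hence a closed immersion. The geometric points of its image are the pairs $((\ell_\tau)_\tau,H)$ with $N\subset H$, which are exactly the geometric points of $Q$. Both schemes are reduced, so $Q\cong\Sub_{m-|I|}(X')$ over $P$.

By induction, $Q\to P$ is a tube equivalence. Lemma \ref{lem-formal}(ii) now shows that $Z_I\to S_I$ is one as well.
\end{proof}

\section{Rapoport--Zink spaces}

\subsection{An exhaustion of the connected components}
Let $\XX$ be as in (L) or (C). The functor $\cM$ assigns to a $W$-scheme $S$ on which $p$ is locally nilpotent the set of isomorphism classes of pairs $(X,\rho)$. Here $X$ is a $p$-divisible group over $S$, and
\[
\rho:\XX_{\bar S}\dashrightarrow X_{\bar S}
\]
is a quasi-isogeny over the closed subscheme $\bar S$ defined by $p$. In case (C), $X$ has an $\cO$-action and an $\cO$-linear principal polarization, given up to $\zz_p^\times$. The map $\rho$ is then $\cO$-linear and respects the polarizations up to a locally constant factor in $\qq_p^\times$. The determinant condition on $\Lie X$ is automatic, because $\cO$ is unramified and the polarization is principal.

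By \cite[Theorems 2.16 and 3.25, and 3.82]{RZ}, $\cM$ is a separated formal scheme, formally smooth and locally formally of finite type over $W$.

\begin{lemma}\label{lem-exhaust}
Every point of $\cM(k)$ lies in an open and closed subset $C\subset\cM_{\red}$ of the following form: $C$ is an increasing union of closed projective subvarieties $Z_m$, and each map $Z_m\to\Spec k$ is a tube equivalence.
\end{lemma}

\begin{proof}
Replacing $\XX$ by the $p$-divisible group at the given point does not change $\cM$ up to isomorphism. So we may assume that the point is $(\XX,\mathrm{id})$. Write $\XX=\XX'\times\XX''$, where $\XX'$ is bi-infinitesimal and $\XX''$ is the product of the \'etale and multiplicative parts. This decomposition respects the $\cO$-action and the polarization.

Let $C$ be the set of points at which $\rho$ has height zero and induces isomorphisms on the \'etale and multiplicative parts. We check that $C$ is open and closed. The height of $\rho$ is locally constant. The universal group over $\cM_{\red}$ has constant $p$-rank, so it has a connected-\'etale sequence \cite[II.4.9]{Mes}. On \'etale quotients, $\rho$ induces an isomorphism of the associated $\qq_p$-local systems. The locus where this identifies the two $\zz_p$-lattices is open and closed. The same argument, applied to duals, handles the multiplicative parts.

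If $\XX'=0$, then $C$ is a single point and there is nothing more to prove. Otherwise let $h$ be the height of $\XX'$, and put
\[
Z_m=\Sub_{mh}(\XX').
\]
In case (C) we use $p^{2m}$ times the given principal polarization of $\XX'$, which has degree $p^{2mh}$. By Theorem \ref{thm-sub}, $Z_m\to\Spec k$ is a tube equivalence.

For a subgroup $H$ parametrized by $Z_m$, let $q_H:\XX'\to\XX'/H$ be the quotient map. The assignment
\[
H\longmapsto\bigl((\XX'/H)\times\XX'',\ p^{-m}q_H\times\mathrm{id}\bigr)
\]
defines a morphism $Z_m\to C$; in case (C), the quotient carries the descended principal polarization. The subgroup $H$ can be recovered from the quasi-isogeny, so this is a monomorphism. It is proper, and hence a closed immersion.

The images increase with $m$, as one sees by replacing $H$ with its inverse image under multiplication by $p$. Finally, at a geometric point of $C$ we have $\rho=\rho'\times\rho''$, where $\rho''$ is an isomorphism and $\rho'$ has height zero. For large $m$, the map $p^m\rho'$ is an isogeny whose kernel has order $p^{mh}$. In case (C) the similitude factor of $\rho$ is a unit, because $\rho$ has height zero. So in both cases this kernel is a point of $Z_m$. The images of the $Z_m$ therefore cover $C$.
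\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $C=\bigcup_mZ_m$ be as in Lemma \ref{lem-exhaust}. The completion of $\cM$ along $Z_m$ is a thickening of $Z_m$, and its structure map to $\Spf W$ is a lift of $Z_m\to\Spec k$. By Lemma \ref{lem-formal}(i), the map from the tube
\[
U_m=\red^{-1}(Z_m)\subset\cM_K
\]
to a point is a quasi-equivalence.

The analytic space $U_m$ is smooth: it is rig-smooth because $\cM$ is formally smooth, and it has no boundary because $Z_m$ is proper. Smooth analytic spaces over a nontrivially valued field are locally contractible \cite[Theorem 9.1]{Ber99}. Hence $U_m$ is weakly contractible by Lemma \ref{lem-hurewicz}.

The set $U=\red^{-1}(C)$ is the increasing union of the open sets $U_m$. Any map from a sphere to $U$ has image in some $U_m$, so $U$ is weakly contractible. It is also open and closed in $\cM_K$, and so it is a connected component. The sets $C$ cover $\cM_{\red}$, since they are open and contain all its $k$-points. Every component of $\cM_K$ therefore arises in this way.

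Suppose now that $K$ has a countable dense subset. Then $U$ is locally compact, Hausdorff and second countable, and hence metrizable. It has finite covering dimension \cite[Theorem 3.2.6]{Ber90}. A finite-dimensional, locally contractible, separable metric space is an absolute neighborhood retract \cite[V.7.1]{Hu}, and so it has the homotopy type of a CW complex \cite{Mil}. By Whitehead's theorem, $U$ is contractible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
A compact subset of $\cM_K$ lies in the tube of a projective closed subvariety $Z\subset\cM_{\red}$. Choose $a$ such that $p^a\rho$ and $p^a\rho^{-1}$ are isogenies over $Z$. If $\gamma Z\cap Z\ne\emptyset$, then $p^{2a}\gamma$ and $p^{2a}\gamma^{-1}$ are endomorphisms of $\XX$. These conditions define a compact subset of $J$, which meets $\Gamma$ in a finite set.

Thus $\Gamma$ acts properly discontinuously on $\cM_K$. The stabilizers of points are finite, and hence trivial. So $\cM_K\to\Gamma\backslash\cM_K$ is a covering map, and the claim follows from Theorem \ref{thm-main}.
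\end{proof}

\subsection{Remarks on other data}

\begin{rmk}\label{rmk-limits}
The proof of Theorem \ref{thm-sub} needs every choice of lines $\ell_\tau$ to lead to another problem of the same kind. In case (L) this holds because only the order of the subgroup is prescribed. In case (C) it holds because the lines are automatically isotropic, and because a principal polarization forces the determinant condition.

For linear data over a nontrivial unramified extension, or for unitary data, the signature prescribes relations between the lengths of the eigenspaces of the subgroup. A given copy of $\alpha_p$ need not extend to a subgroup with those lengths. We have no proof of contractibility for these data in general.
\end{rmk}

\end{document}
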